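\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bp}{\mathbf p}
\newcommand{\bd}{\mathbf d}
\newcommand{\sg}{\mathsf g}
\newcommand{\sh}{\mathsf h}
\newcommand{\cc}{\mathsf c}
\newcommand{\st}{\mathsf t}
\newcommand{\diam}{\operatorname{diam}}

\title{\textbf{The law of typical distances and the diameter\\ of high-genus triangulations}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotic law of the distance between two random points of a uniform triangulation with $2n$ faces and genus $g$, whenever $g\to\infty$ and the number of vertices is $n^{1-o(1)}$. When $g$ is proportional to $n$, this distance is $D\log n+O(1)$ with an explicit $D$, and we prove that the diameter is $3D\log n+O(1)$. This sharpens a theorem of Lions and gives the convergence of the rescaled diameter conjectured by Budzinski, Chapuy and Louf. When $1\ll g\ll n$, typical distances are equivalent to $(n/240g)^{1/4}\log g$. The proofs rest on an asymptotic formula for the number of triangulations with boundaries, which we derive from Kontsevich's formula and from an estimate of Guo, Yang and Zagier on intersection numbers.
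\end{abstract}

\section{Introduction}

\paragraph{Distances in high genus.}
A uniform triangulation whose genus is proportional to its size is locally planar, but at large scales it resembles a sparse random graph. Budzinski and Louf \cite{BL} showed that its local limit is a planar stochastic hyperbolic triangulation (PSHT) of Curien \cite{Cur}. Budzinski, Chapuy and Louf \cite{BCL} proved that its typical distances and its diameter have order $\log n$, and that the difference of two typical distances is tight. They conjectured that both quantities converge after division by $\log n$. Lions \cite{Lio} proved this for typical distances, using his local limit theorem for triangulations with boundaries \cite{Lio2}. As far as we know, his is the sharpest result to date.

For sparse random graphs one knows much more: the law of typical distances \cite{HHV}, and the diameter up to an additive constant \cite{RW}. For triangulations, a basic obstacle has been enumeration. Their number was known only up to a factor $e^{o(n)}$, together with limits of ratios \cite{BL,Lou}, while equivalents were available for simpler models such as unicellular maps \cite{EFLW}. We remove this obstacle and reach the same precision as for random graphs.

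\paragraph{Main theorems.}
Let $T_{n,g}$ be uniform among the $\tau(n,g)$ rooted triangulations of genus $g$ with $2n$ faces, loops and multiple edges being allowed. It has $N=n+2-2g$ vertices, and $d$ denotes its graph distance. Throughout the paper, $g=g_n$ satisfies
\begin{equation}\label{hyp}
g\to\infty\qquad\text{and}\qquad n-2g=n^{1-o(1)} .
\end{equation}
Set $\theta=g/n$. By \cite{BL} there is a unique $h\in(0,\frac14)$ such that
\begin{equation}\label{defh}
\frac{h\log(1/m)}{\rho s}=\frac{1-2\theta}{6},\qquad\text{where}\quad s=\sqrt{1-4h},\quad m=\frac{1-s}{1+s},\quad \rho=1+8h .
\end{equation}
All these numbers depend on $n$ through $\theta$, as do
\[
\lambda=\frac{h}{\rho^{3/2}},\qquad D=\frac1{\log(1/m)},\qquad \kappa=\frac{1+10m+m^2}{6m(1-m)^4}.
\]
Let $x,y$ be the origins of two independent uniform oriented edges of $T_{n,g}$. The theorem of \cite{Lio} states that $d(x,y)/(D\log n)\to1$ in probability when $g/n$ has a limit in $(0,\frac12)$. Our first result gives the whole law, in a wider range.

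\begin{theorem}\label{thm:typ}
Assume \eqref{hyp}. For $n$ large enough and every integer $k$,
\[
\Big|\PP\big(d(x,y)>k\big)-\Psi\Big(\frac{\kappa\,m^{-k}}{n}\Big)\Big|\le g^{-1/1000},
\qquad\text{where}\quad\Psi(\zeta)=\int_0^\infty\frac{e^{-t}}{1+\zeta t}\,dt .
\]
\end{theorem}

If $E_0,E_1,E_2$ are independent standard exponential variables, then $\Psi(\zeta)=\EE[e^{-\zeta E_1E_2}]$. So the distribution function of $d(x,y)$ is uniformly close to that of
\[
\Big\lceil D\log\frac{n\,E_0}{\kappa\,E_1E_2}\Big\rceil .
\]

\begin{corollary}\label{cor}
Under \eqref{hyp}, $d(x,y)/(D\log g)\to1$ in probability, and the same holds for two independent uniform vertices. If $\liminf g/n>0$, then $d(x,y)-D\log n$ is tight. If $g=o(n)$, then $D\sim(n/240g)^{1/4}$ and $d(x,y)/D-\log(120g)$ converges in law to $\log\frac{E_0}{E_1E_2}$.
\end{corollary}

Given $g\to\infty$, the second condition in \eqref{hyp} says exactly that $D\log g\to\infty$. Our second result concerns the diameter.

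\begin{theorem}\label{thm:diam}
Assume \eqref{hyp} and $\liminf g/n>0$. Then $\diam(T_{n,g})-3D\log n$ is tight.
\end{theorem}

In particular, when $g/n$ has a limit in $(0,\frac12)$, the diameter divided by $\log n$ converges in probability to three times the constant of \cite{Lio}. We do not treat the diameter when $g=o(n)$, and we do not identify the law of its fluctuations. Along the way we obtain the following equivalent.

\begin{theorem}\label{thm:count}
Under \eqref{hyp},
\[
\tau(n,g)\sim\frac{s^2}{6\pi^2n}\sqrt{\frac{h\,\theta^3}{3\rho\,\big(s^4-2\theta(1-2h+16h^2)\big)}}\;(2g-2)!\,\Big(\frac{3\sqrt\rho}{\theta s}\Big)^{2g}\lambda^{-N}.
\]
\end{theorem}

\paragraph{Strategy of the proof.}
As in \cite{Lio}, we follow the perimeter of a hull from one layer to the next. As is usual for random graphs, we do so from both $x$ and $y$ and wait for the two hulls to touch. There are three ingredients.
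\begin{itemize}
\item \textbf{Enumeration.} Kontsevich's formula \cite{Kon} expresses the number of triangulations with boundaries as a positive combination of intersection numbers. Guo, Yang and Zagier \cite{GYZ}, extending work of Aggarwal \cite{Agg}, estimated these numbers uniformly in the number of marked points. This is our main external input. It turns the enumeration into a local limit theorem for a two-dimensional random walk.
\item \textbf{Growth of hulls.} The first layers have almost the same law as in the PSHT, and they produce $E_1$ and $E_2$. Afterwards the perimeter is multiplied by almost exactly $m^{-1}$ at each layer, even though handles appear. Hulls of perimeters $P$ and $Q$ avoid each other with probability about $\exp(-\rho PQ/(6hn))$, which produces $E_0$.
\item \textbf{Tentacles.} A hull stays small during $t$ layers with probability of order $m^t$. The longest of the tentacles found in \cite{BCL} therefore have length $D\log n+O(1)$. A diameter consists of two of them and of a typical geodesic.
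\end{itemize}

\paragraph{Structure of the paper.}
Section~\ref{sec:prel} sets up the exploration and recalls the planar formulas. In Section~\ref{sec:dist} we state the enumeration and growth estimates, and deduce Theorems~\ref{thm:typ} and~\ref{thm:diam} from them. The enumeration estimates and Theorem~\ref{thm:count} are proved in Section~\ref{sec:enum}, and the growth estimates in Section~\ref{sec:growth}.

\tableofcontents

\section{Preliminaries}\label{sec:prel}

\subsection{Definitions}\label{sec:def}

We will also use the notation
\[
\alpha=\frac{3\sqrt\rho}{\theta s},\quad \beta=\frac\rho h,\quad \gamma=\frac{\beta}{2g\alpha},\quad a=\frac{s}{\sqrt\rho},\quad b=\frac{1-s}{2\sqrt\rho},\quad H(p)=s\sum_{j<p}\binom{2j}{j}h^j .
\]
Then $1+a/b=m^{-1}$, $\gamma/a=\beta/(6n)$ and $\kappa=\beta/(6(1-m)^4)$. The function $H$ increases from $H(1)=s$ to $1$, and $1-H(p)\le(4h)^p\le e^{-s^2p}$. With $L(y)=\sum_{j\ge0}y^j/(2j+3)$, equation \eqref{defh} reads
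\begin{equation}\label{theta}
\frac{2\theta\rho}{s^2}=1-12hL(s^2)=\sum_{j\ge1}\frac{6s^{2j}}{(2j+1)(2j+3)} .
\end{equation}
Hence $s^4/15\le\theta\le s^4/2$, and $\theta\sim s^4/15$ as $\theta\to0$. Moreover $h\le m\le4h$, and \eqref{hyp} gives $h=g^{-o(1)}$.

\medskip\noindent\textbf{Convention.} The letters $C$ and $c^{-1}$, and the constants implicit in $O(\cdot)$, stand for positive quantities bounded by a fixed power of $1/h$. They may change from line to line. They are always $g^{o(1)}$, and they are ordinary constants if $\limsup g/n<\frac12$. We always take $n$ large. For example $b\ge c$, $a\ge cs$ and $cs^5/g\le\gamma\le Cs^5/g$. Powers of $s$ are kept explicit because $s\to0$ when $g=o(n)$.
\medskip

A \emph{surface} is a connected oriented gluing of finitely many triangles in which some sides are left unglued. These sides form vertex-disjoint simple cycles, the \emph{boundaries}, which are numbered and rooted. Surfaces are the triangulations of multi-polygons of \cite{Lio}. A single edge counts as a disc of perimeter $2$. Consider a surface of genus $\sg$ with boundary lengths $\bp=(p_1,\dots,p_\ell)$ and $v$ internal vertices. Its \emph{type} is
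\[
\sigma=(\chi,\bp,v),\qquad\text{where }\chi=2\sg-2+\ell .
\]
We write $|\bp|=\sum p_i$, and $\phi(\sigma)$ for the number of surfaces of type $\sigma$. The \emph{dual} of a surface is a ribbon graph with a trivalent vertex for each triangle and a leaf for each boundary edge. It has $\ell$ faces containing $p_1,\dots,p_\ell$ leaves, and $v$ faces without leaves.

Given an oriented edge $e$ of a triangulation, graft a leaf on the dual edge, on the side of the origin of $e$. This classical \emph{root transformation} doubles $e$ and creates a boundary of length $1$ at its origin. It preserves distances, and it gives
\begin{equation}\label{root}
\tau(n,g)=\phi(2g-1,(1),N-1).
\end{equation}
Now mark a second oriented edge, with a different origin and a different underlying edge. Transforming both edges is an injection into the surfaces of type $(2g,(1,1),N-2)$. It misses at most $2\tau(n,g)$ surfaces, those whose two leaves are grafted on the same dual edge.

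\subsection{Combinatorics}

Let $\sh=\sh(u)$ be the power series solving $\sh=u\varrho^{3/2}$, where $\varrho=1+8\sh$. Thus $\sh(\lambda)=h$ and $\varrho(\lambda)=\rho$. By Lagrange inversion, $[u^k]\sh$ is positive and of order $k^{-3/2}\lambda_c^{-k}$ for $k\ge1$, where $\lambda_c=1/(12\sqrt3)$. Since $d\log\sh/d\log u=\varrho/(1-4\sh)$, we have
\begin{equation}\label{tilt}
\log(\lambda_c/\lambda)=O(s^4),\qquad \sh(\lambda e^{s^4t})=h\,(1+O(s^2t))\quad\text{for }|t|\le c .
\end{equation}
Krikun's enumeration of discs and cylinders \cite{Kri07} (see also \cite[Section 1.1]{Bud}) reads
\begin{align}
\sum_{p,v}\phi(-1,(p),v)\,u^vz^p&=\frac u2\Big(\Big(1-\frac{\varrho z}{\sh}\Big)\sqrt{1-4\varrho z}-1\Big)+\frac z2,\label{disc}\\
\sum_v\phi(0,(p,q),v)\,u^v&=\frac{pq}{2(p+q)}\binom{2p}p\binom{2q}q\varrho^{p+q}\le(4\varrho)^{p+q}.\label{cyl}
\end{align}

\subsection{Peeling exploration}

A \emph{step} selects a boundary edge of the unexplored surface and removes the triangle incident to it. If the third vertex of this triangle is internal, the boundary gains one edge. If it lies on another boundary, the two boundaries merge. If it lies on the same boundary, that boundary splits in two. In the last two cases the third vertex is duplicated, $|\bp|$ increases by $1$ and the total value of $\chi$ decreases by $1$.

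When a split disconnects the surface, we keep the component with the larger $\chi$ (the left one in case of a tie). The other component is revealed entirely and \emph{discarded}. A vertex is \emph{discovered} when it stops being an internal vertex of the unexplored surface.

A step is \emph{ordinary} if its third vertex is internal or if it discards a disc. A disc of perimeter $i+1$ \emph{swallows} $i$ boundary vertices, on the left or on the right of the peeled edge. All other steps are \emph{exceptional}. The \emph{cost} of an exceptional step is $1$ if it discards nothing, and
\[
1+\chi'+s^2|\bp'|+s^4v'
\]
if it discards a surface of type $(\chi',\bp',v')$. Ordinary steps cost nothing.

A \emph{history} is a finite sequence of steps, including the discarded surfaces. The decomposition above is bijective. So if we start from a uniform surface of type $\sigma_0$, a given history leading to type $\sigma$ has probability $\phi(\sigma)/\phi(\sigma_0)$, and given this history the unexplored surface is uniform of type $\sigma$. The \emph{weight} of the history is $\omega(\sigma)/\omega(\sigma_0)$, where
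\[
\omega(\chi,\bp,v)=\Gamma(\chi)\,\alpha^\chi\beta^{|\bp|}\lambda^{-v}.
\]
It is the product of the weights of the steps.

For an ordinary step, let $\delta$ be the change of $|\bp|$, let $R$ be the number of vertices swallowed on the right, and let $V$ be the number of vertices discovered. Its weight is $\lambda^V\beta^\delta$. Summing over all ordinary steps on an infinite boundary, we get from \eqref{disc}
\begin{equation}\label{step}
\sum u^Vz^\delta=1+u\Big(z-\frac{\varrho}{\sh}\Big)\sqrt{1-\frac{4\varrho}z}.
\end{equation}
At $(u,z)=(\lambda,\beta)$ this equals $1$. The weights of ordinary steps thus form a probability law $\nu$, which is the peeling law of the half-plane triangulation of \cite{Bud}.

\subsection{Hulls}\label{sec:hulls}

We use a version of the peeling by layers of Angel \cite{Ang}. The initial surface has a \emph{red} boundary of length $1$ at a red vertex $x$, and possibly a \emph{blue} one at a blue vertex $y$. A step has the colour of the peeled boundary. It gives this colour to the boundaries it creates and to the vertices it discovers. A \emph{contact} is a step whose third vertex lies on a boundary of the other colour. The exploration stops at the first contact.

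A red \emph{layer} is performed as follows. At its start, all vertices of red boundaries are declared \emph{old}. Old vertices are partitioned into \emph{arcs} of consecutive vertices, initially one arc for each boundary, cut at its root. We choose an arc by a fixed rule, and repeatedly peel the edge just to the left of it. We choose again when the arc is empty or after an exceptional step. Ordinary steps only shorten arcs. When an exceptional step duplicates an old vertex, both copies are old and its arc is cut in two there. The layer ends when no old vertex remains. Blue layers are defined in the same way, and we switch colours only between layers.

\begin{lemma}\label{lem:dist}
The following statements hold, and so do those obtained by exchanging the colours.
\begin{enumerate}
\item[(a)] During the $r$-th red layer, red boundary vertices are within distance $r$ of $x$, and old ones within distance $r-1$. A contact during this layer, after $r'$ blue layers, implies $d(x,y)\le r+r'$.
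\item[(b)] Suppose that $r$ red layers are complete, with no contact, and that no blue step has discarded a red boundary. Then a path of length at most $r$ from $x$ visits only red vertices, unless it meets a blue boundary discarded by a red step.
\end{enumerate}
\end{lemma}

\begin{proof}
Every peeled edge has an old endpoint, which gives (a). We prove (b) by induction on $r$. Consider a path of length $r$ that avoids the blue boundaries in question. Its penultimate vertex was red after layer $r-1$, so it lies on no boundary after layer $r$. All its triangles have therefore been revealed, necessarily by red steps. Their vertices are red or lie on a blue boundary discarded by a red step.
\end{proof}

Starting from one boundary, $r$ layers of ordinary steps reveal its hull of radius $r$. Let $Z_r(p,q)$ be the total weight of such histories from length $p$ to length $q$. We use Krikun's skeleton decomposition \cite{Kri04,CLG}, as computed for the PSHT in \cite[Section 2.2]{Bud}. It gives
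\[
Z_r(p,q)=\frac pq\,[z^p]f_r(z)^q,\qquad f_r(z)=1-\frac{\sinh^2\mu}{\sinh^2\big(r\mu+\operatorname{argsh}\frac{\sinh\mu}{\sqrt{1-z}}\big)},\qquad e^{-2\mu}=m,
\]
where $f_r$ is a probability generating function with mean $m^r$. Together with \eqref{step}, this yields
\begin{equation}\label{Zbound}
Z_r(p,q)\le m^r,\qquad\sum_qZ_r(p,q)\le1,\qquad Z_r(1,q)=m^ru_r\,\pi_r^{q-1},
\end{equation}
where
\begin{equation}\label{upi}
u_r=\frac{(1-m)^3(1+m^{r+1})}{(1+m)(1-m^{r+1})^3},\qquad 1-\pi_r=\frac{(1-m)^2m^r}{(1-m^{r+1})^2}.
\end{equation}
For $p=1$, multiplying the weight of each history by $H(q)/H(1)$ gives a probability law. It is the law of the hull of radius $r$ in the PSHT of parameter $\lambda$ \cite[Section 1.2]{Bud}. All these facts hold for every $h\in(0,\frac14)$.

\section{From the growth of hulls to distances}\label{sec:dist}

We first state the four results that are proved in Sections~\ref{sec:enum} and~\ref{sec:growth}. Call a type \emph{regular} if
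\[
|\chi-2g|\le g^{0.1},\qquad \ell\le g^{0.1},\qquad s^2|\bp|\le g^{0.52},\qquad s^4|N-v|\le g^{0.52},
\]
and \emph{small} if moreover the last two quantities are at most $g^{0.4}$. Two regular types are \emph{close} if their values of $s^2|\bp|$, and their values of $s^4v$, differ by at most $g^{0.4}$.

\begin{theorem}\label{thm:enum}
There is a number $A=A(n,g)>0$ with the following properties. Define $F$ by
\[
\phi(\sigma)=A\,\omega(\sigma)\,F(\sigma)\prod_{i=1}^\ell H(p_i).
\]
\begin{enumerate}
\item[(i)] If $\chi\ge g/2$, then $F(\sigma)\le C$.
\item[(ii)] If $\sigma$ is small, then $F(\sigma)=1+O(g^{-0.05})$. If $\sigma$ and $\sigma'$ are close, then $F(\sigma')/F(\sigma)=1+O(g^{-0.05})$.
\item[(iii)] For all $\chi\ge0$ and all $\bp$,
\[
\sum_v\phi(\chi,\bp,v)\,\lambda^ve^{c(s^2|\bp|+s^4v)}\le C\,\Gamma(\max(\chi,1))\,(5\alpha/4)^\chi\beta^{|\bp|}.
\]
\end{enumerate}
\end{theorem}

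\begin{lemma}\label{lem:exc}
Consider one step from a type with $\chi\ge g$ and $\ell\le g^{0.1}$. For each choice of the third vertex, the exceptional step that discards nothing has weight $O(\gamma)$. The sum of $\text{weight}\times e^{c\cdot\text{cost}}$ over all other exceptional steps is $O(\gamma\ell s^{-2})$.
\end{lemma}

An initial type is \emph{admissible} if it is small, has genus $g$ and at most two boundaries, and satisfies $\prod H(p_i)\ge c$. From an admissible type, (i) and (ii) give
\begin{equation}\label{dom}
\PP(\text{history})\le C\times\text{weight}\qquad\text{for every history ending with }\chi\ge g/2 .
\end{equation}
Set $K=\lfloor s^{-3}g^{0.51}\rfloor$ and $\Delta=s^{-2}g^{0.06}$.

\begin{definition}
A history of at most $K$ steps is \emph{good} if the following conditions hold.
\begin{enumerate}
\item[(G1)] Its total cost is at most $g^{0.03}$.
\item[(G2)] Cut the sequence of its ordinary steps into blocks of $\lceil s^{-3}g^{0.08}\rceil$ steps. For every $k$, the first $k$ steps of any block satisfy $|\sum\delta-ak|\le\Delta$, $|\sum R-bk|\le\Delta$ and $\sum V\le Cs^{-4}g^{0.08}$.
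\item[(G3)] During a maximal stretch of ordinary steps, no boundary length falls more than $\Delta$ below its value at the start of the stretch.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:good}
Explore a uniform surface of admissible type for at most $K$ steps, with any algorithm and any stopping rule. The history is good with probability at least $1-\exp(-g^{0.02})$.
\end{proposition}

By (G1) and (G2), any $k$ consecutive steps of a good history satisfy
\begin{equation}\label{lln}
\begin{gathered}
\text{change of }|\bp|=ak+O(\Delta+sg^{-0.02}k),\qquad \textstyle\sum R=bk+O(\Delta+sg^{-0.02}k),\\
\text{number of discovered vertices}=O(s^{-4}g^{0.08}+k/s).
\end{gathered}
\end{equation}
Here $R=0$ for exceptional steps. In particular, all types met along a good history are regular, and a further exceptional step of cost at most $g^{0.03}$ leads to a close type. Suppose that we peel a boundary of length $p$ after a good history, and that the boundaries of the other colour have lengths $q_j$. By (ii), the step is a contact with probability
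\begin{equation}\label{contact}
(1+O(g^{-0.05}))\,\gamma\sum_jq_j\,\frac{H(p+q_j+1)}{H(p)H(q_j)}\ \ge\ \frac\gamma2\sum_jq_j .
\end{equation}
The \emph{length of a colour} is the total length of its boundaries. In a good history without contact, steps of the other colour change it by at most $s^{-2}g^{0.03}$ in total.

\begin{proposition}\label{prop:growth}
Consider a good exploration by layers from an admissible type, up to the time it is stopped.
\begin{enumerate}
\item[(a)] A layer whose colour has initial length $P$ lasts $O(P+s^{-2}g^{0.09})$ steps.
\item[(b)] Suppose that successive layers of one colour start from length $P_0\ge s^{-2}g^{0.13}$. Unless the exploration is stopped earlier, the $j$-th of them ends after $k_j$ steps in all, with length $P_j$, where both $P_j$ and $P_0+ak_j$ are equal to $(1+O(g^{-0.01}))\,m^{-j}P_0$.
\end{enumerate}
\end{proposition}

\subsection{Typical distances}

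Write $\zeta_k=\kappa m^{-k}/n$. Since $s\le1-m\le2s$, we have $\kappa/n=g^{-1+o(1)}$. We also note that
\begin{equation}\label{Psi}
1-\Psi(\zeta)\le\zeta,\qquad\Psi(\zeta)\le\frac{1+\log(1+\zeta)}{\zeta}.
\end{equation}

\begin{proposition}\label{prop:typ}
Let $x,y$ be the boundary vertices of a uniform surface of type $(2g,(1,1),v)$, where $0\le N-v\le g^{0.1}$. Then $|\PP(d(x,y)>k)-\Psi(\zeta_k)|\le g^{-0.002+o(1)}$, uniformly in $k$ and $v$.
\end{proposition}

\begin{proof}
By monotonicity, \eqref{Psi} and $m=g^{-o(1)}$, we may assume that $g^{-0.002}\le\zeta_k\le g^{0.002}$. Let $r_1=\lfloor k/2\rfloor$ and $r_2=\lceil k/2\rceil$, so that $m^{-r_i}$ lies between $g^{0.499-o(1)}$ and $g^{0.501+o(1)}$. Let $r_0$ be minimal with $m^{-r_0}\ge g^{0.15}$.

\emph{The first layers.} Let $P$ be the perimeter of the PSHT hull of radius $r_0$, and $V$ its number of discovered vertices. By \eqref{Zbound}, $\PP(P=q)$ is proportional to $H(q)\pi_{r_0}^q$. As $\sum_q(1-H(q))\le s^{-2}$, this law is within $O(m^{r_0})$ of a geometric law in total variation. To bound $V$, let $\lambda'=\lambda e^{cs^4}$, with associated $h'$ and $\beta'$. The hull law of parameter $\lambda'$ has mass $1$, and $H(q)/H(1)$ increases with $h$. Hence $\EE[(\lambda'/\lambda)^V(\beta'/\beta)^{P-1}]\le1$, and \eqref{tilt} gives
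\[
\EE\exp(cs^4V-Cs^2P)\le1 .
\]
Thus $s^2P\le g^{0.16}$ and $s^4V\le g^{0.2}$ outside an event of probability $O(g^{-0.1})$.

Now perform $r_0$ red layers and then $r_0$ blue layers on our surface. By Theorem~\ref{thm:enum}(ii), an ordinary history that ends in a small type has the same probability as for two independent PSHT hulls, up to a factor $1+O(g^{-0.05})$. We can therefore couple the exploration with independent exponential variables $E_1,E_2$ so that the following holds with probability $1-O(g^{-0.002})$. All steps are ordinary, the type reached is admissible, $g^{-0.002}\le E_i\le\log g$, and the two boundary lengths are
\begin{equation}\label{P0}
P^{(i)}=(1+O(g^{-0.1}))\frac{E_i\,m^{-r_0}}{(1-m)^2}\in[s^{-2}g^{0.14},s^{-2}g^{0.16}].
\end{equation}

\emph{The next layers.} Condition on such a history, and count steps and costs afresh from there. Perform $r_1-r_0$ red layers and then $r_2-r_0$ blue layers. If the new history is good, this takes fewer than $K$ steps by Proposition~\ref{prop:growth}.

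Call a step an \emph{accident} if it is a red contact, or discards a surface other than a disc, or is a non-separating split creating a boundary shorter than $s^{-2}g^{0.12}$. After a good history without accident, (G1) and (G3) show that every boundary is longer than $\frac12s^{-2}g^{0.12}$. So all factors $H(p_i)$ are $1-O(e^{-g^{0.11}})$. By Theorem~\ref{thm:enum}(ii) and Lemma~\ref{lem:exc}, the next step is an accident of cost at most $g^{0.03}$ with probability $O(\gamma s^{-2}g^{0.16})$. We sum over $K$ steps and use Proposition~\ref{prop:good}. With probability $1-O(g^{-0.3})$, the history is good and has no accident.

On this event, $d(x,y)>k$ if and only if there is no contact. Indeed, a contact gives $d(x,y)\le k$ by Lemma~\ref{lem:dist}(a). Without contact, the balls of radii $r_1$ and $r_2$ around $x$ and $y$ share no vertex, by Lemma~\ref{lem:dist}(b).

As long as the history is good and has no accident, we have the following estimates, each up to a factor $1+O(g^{-0.01})$. The red layers end with length $Q=m^{r_0-r_1}P^{(1)}$. The blue layers require $k_*=m^{r_0-r_2}P^{(2)}/a$ steps. By \eqref{contact}, each blue step is a contact with conditional probability $\gamma Q$. Sandwiching the time of contact between two geometric variables, we see that the conditional probability of $\{d(x,y)>k\}$ is $\exp(-\gamma Qk_*)+O(g^{-0.01})$. Finally, by \eqref{P0},
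\[
\gamma Qk_*=\frac{\beta}{6n}\,m^{2r_0-k}P^{(1)}P^{(2)}=(1+O(g^{-0.1}))\,\zeta_kE_1E_2 .
\]
Taking expectations finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typ} and Corollary~\ref{cor}]
We have $2g\alpha\beta\lambda s=6n$. So \eqref{root} and Theorem~\ref{thm:enum}(ii) give
\begin{equation}\label{tworoots}
\phi(2g,(1,1),N-2)=(1+O(g^{-0.05}))\,6n\,\tau(n,g).
\end{equation}
By invariance under rerooting, the first random edge may be taken to be the root. By \eqref{tworoots}, the injection of Section~\ref{sec:def} couples $(T_{n,g},x,y)$ with a uniform surface of type $(2g,(1,1),N-2)$, with failure probability $O(g^{-0.05})$. Theorem~\ref{thm:typ} now follows from Proposition~\ref{prop:typ}.

By \eqref{Psi}, for fixed $\varepsilon>0$, the probability that $|d(x,y)/(D\log g)-1|>\varepsilon$ is at most a negative power of $g$. As observed in \cite{Lio}, the law of two uniform vertices has density at most $(6n/N)^2$ with respect to that of $(x,y)$. This is $g^{o(1)}$, which proves the first claim of the corollary. If $\liminf g/n>0$, then $D$ and $D\log\kappa$ are bounded. If $g=o(n)$, then $s^4\sim15\theta$, so $1/D\sim2s\sim(240\theta)^{1/4}$ and $n/\kappa\sim8s^4n\sim120g$. The other claims follow.
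\end{proof}

\subsection{Upper bound on the diameter}

In this subsection and the next, $\liminf g/n>0$. Then $s$ is bounded below and $m\le m_0$ for a constant $m_0<1$. We let the fixed powers in our convention depend on $m_0$. The types $(2g-1,(1),N-1)$ and $(2g,(1,1),N-2)$ are now admissible. Every $C$ is at most a fixed power of $1/m$, so $Cm^M\to0$ as $M\to\infty$, uniformly in $n$. Theorem~\ref{thm:diam} thus follows from Propositions~\ref{prop:up} and~\ref{prop:low} below.

\begin{lemma}\label{lem:slow}
Let $1\le k_1\le g^{0.2}$. Fix a starting state between two layers. Consider the histories made of $t$ complete layers of one colour and of at most $k_1$ steps, along which $|\bp|\le k_1$, $\chi\ge g$ and $\ell\le g^{0.1}$. Their total weight is at most $2k_1m^t$.
\end{lemma}

\begin{proof}
At each step, the ordinary outcomes have total weight at most $1$. By Lemma~\ref{lem:exc}, the exceptional ones have total weight $O(k_1/n)$. So, from any state, the layers that contain an exceptional step have total weight $O(k_1^2/n)$.

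The weight of $t'$ successive ordinary layers factorises over the boundaries of the colour. Apply the first bound of \eqref{Zbound} to one boundary and the second bound to the others. This shows that such stretches have total weight at most $k_1m^{t'}$. Summing over the positions of the other layers, we get the bound
\[
\sum_j\binom tj\,k_1^{j+1}m^{t-j}\Big(\frac{Ck_1^2}n\Big)^j=k_1m^t\Big(1+\frac{Ck_1^3}{mn}\Big)^t .
\]
We conclude because $t\le k_1\le g^{0.2}$.
\end{proof}

\begin{proposition}\label{prop:up}
For each fixed integer $M\ge1$, with $k=\lceil3D\log n\rceil+3M$, we have $\PP(\diam(T_{n,g})>k)\le Cm^M+o(1)$.
\end{proposition}

\begin{proof}
Let $k_0=g^{0.15}$ and $t_*=\lceil D\log(nk_0)\rceil+M$. The \emph{first phase} of a colour consists in performing layers until one of them ends with that colour having length at least $k_0$. By \eqref{lln} and Proposition~\ref{prop:growth}(a), there is $k_1=O(k_0)$ which, in a good history, bounds the number of steps, the value of $|\bp|$ and the number of coloured vertices throughout the first phases.

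\emph{No ball is too small.} Let $\mathcal E$ be the event that every ball of radius $t_*$ has more than $k_1$ vertices. Suppose that the ball around the root has at most $k_1$ vertices, and perform $t_*$ layers from the root. Boundary vertices lie in this ball, and only exceptional steps create repeated boundary vertices. So if the history is good, then $|\bp|\le k_1+g^{0.03}$ throughout, and there are $O(k_0)$ steps by \eqref{lln}. By \eqref{dom}, Lemma~\ref{lem:slow} and Proposition~\ref{prop:good},
\begin{equation}\label{E}
\PP(\mathcal E^c)\le6n\big(Ck_0m^{t_*}+e^{-g^{0.02}}\big)\le Cm^M+o(1).
\end{equation}

\emph{The first phases.} Take a uniform surface of type $(2g,(1,1),N-2)$. Run the red first phase and then the blue one, and stop if the blue boundary is discarded during the red phase. Let $J_1$ and $J_2$ be their numbers of layers. We claim that if $\mathcal E$ holds, $d(x,y)>k$ and the history is good, then both phases are completed and $J_1,J_2<t_*$. Note that $2t_*<k$, because $D\log n\to\infty$.

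By Lemma~\ref{lem:dist}(b) and $\mathcal E$, the red phase cannot complete $t_*$ layers. A contact during it would give $d(x,y)\le t_*$. If it discarded a surface containing $y$, that surface would have $O(g^{0.03})$ vertices. The ball of radius $t_*$ around $y$ would then reach one of its red boundaries, giving $d(x,y)\le2t_*$. So the red phase is completed and $J_1<t_*$. Next, a contact in the first $t_*$ blue layers would give $d(x,y)\le2t_*$. If the blue phase completed $t_*$ layers, then by Lemma~\ref{lem:dist}(b) and $\mathcal E$ a discarded red boundary would be within distance $t_*$ of $y$, with the same conclusion. This proves the claim. Moreover, by \eqref{dom} and Lemma~\ref{lem:slow},
\begin{equation}\label{joint}
\PP(\text{both phases are completed with a good history},\ J_1=t,\ J_2=t')\le Ck_0^2m^{t+t'} .
\end{equation}

\emph{The contact.} Given such a history with $t,t'<t_*$, perform $j_1=\lceil0.35D\log g\rceil$ further red layers and then $j_2=k-t-t'-j_1$ further blue layers, stopping at step $K$ if necessary. We have $j_2\ge0.3D\log n$, and any contact implies $d(x,y)\le k$.

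Suppose that the history stays good and has no contact. By Proposition~\ref{prop:growth}, the red layers take $O(g^{0.5})$ steps, and the red length afterwards remains at least $ck_0m^{-j_1}\ge cg^{0.5}$. The blue layers take at least $\min(K/2,ck_0m^{-j_2})$ steps. By \eqref{contact}, the conditional probability of this scenario is at most
\[
\exp\big(-ck_0^2m^{t+t'-k}/n\big)+\exp(-cg^{0.01}).
\]
Write $t+t'=2t_*-j$ and sum against \eqref{joint}. Using $e^{-z}\le z^{-2}$, we get
\[
n^2\,\PP(\mathcal E,\ d(x,y)>k)\le C\sum_{j\ge0}(j+1)\,m^{2M-j}\exp(-cm^{-M-j})+o(1)\le Cm^{4M}+o(1).
\]
By \eqref{tworoots} and a union bound over pairs of oriented edges, a bound of the same form holds for $\PP(\mathcal E,\ \diam(T_{n,g})>k)$. Adding \eqref{E} gives the result.
\end{proof}

\subsection{Lower bound on the diameter}

A \emph{pocket} is a disc with a boundary of length $1$. Its \emph{base} is its boundary vertex, and $|t|$ is the number of internal vertices of the pocket $t$. For a second moment argument, we need many deep pockets that cannot overlap.

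\begin{lemma}\label{lem:pocket}
For every $r\ge1$ there is a set $\mathcal L$ of pockets with $\sum_{t\in\mathcal L}\lambda^{|t|}\ge cm^r$ and the following properties. Each $t\in\mathcal L$ satisfies $|t|\le r^2+1$, has a vertex at distance more than $r$ from its base, and strictly contains no pocket of $\mathcal L$.
\end{lemma}

\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $m_0$ only. A \emph{tube} of height $\eta$ is an annulus revealed by $\eta$ ordinary layers that start and end with length $1$. Its weight is $\lambda^V$, where $V+1$ is its number of vertices. The tubes of height $\eta$ have total weight $m^\eta u_\eta$. Cutting at each layer that ends with length $1$ decomposes a tube uniquely into irreducible tubes.

Give an irreducible tube the mass $\lambda^Vm^{-\eta}$, and let $f(z)$ be the generating function of these masses by height. Then
\[
\frac{1-z}{1-f(z)}=(1-z)\sum_{j\ge0}u_jz^j=1+\sum_{j\ge1}(u_j-u_{j-1})z^j .
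\]
By \eqref{upi}, $u_j$ converges exponentially fast to $(1-m)^3/(1+m)$, uniformly in $m\le m_0$. So the masses form a probability law, under which $\EE\eta^2$ is bounded.

The masses also sum to $1$ for any other parameter $\lambda'<\lambda_c$, that is, $\EE[(\lambda'/\lambda)^V(m'/m)^{-\eta}]=1$. Apply Jensen's inequality and let $\lambda'\downarrow\lambda$. This gives
\[
\EE V\le\frac{d\log m}{d\log\lambda}\,\EE\eta=\rho s^{-3}\,\EE\eta,
\]
which is bounded. The tube with two triangles shows that $\PP(V=1)\ge\lambda/m\ge1/21$.

Take independent irreducible tubes with parameters $(\eta_j,V_j)$, and let $J\le r$ be the first index with $\eta_1+\dots+\eta_J\ge r$. We have
\[
\PP(V_j\le j\text{ for all }j)\ge e^{-21\EE V},\qquad \PP(\eta_1+\dots+\eta_J>r+M_0)\le\sum_{i\ge1}\PP(\eta>M_0+i)\le\frac{\EE\eta^2}{M_0}.
\]
So there is a bounded $M_0$ such that, with probability bounded below, $V_j\le j$ for all $j\le J$ and the total height is at most $r+M_0$. Concatenate each such sequence of $J$ tubes. Close its starting loop with the \emph{cap}, the pocket made of one triangle, whose internal vertex we call the \emph{tip}. Let $\mathcal L$ be the set of pockets obtained. The claims on size and depth are clear.

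The vertex of the top loop of the $j$-th tube is within distance $V_j\le j$ of every vertex of that tube. It is at distance at least $j+1$ from the tip, and lies on every path from the tip to the base. So the tip is the unique vertex farthest from the base. The pocket therefore determines its cap, and hence its sequence of tubes. It follows that $\sum_{\mathcal L}\lambda^{|t|}\ge c\lambda m^{r+M_0}\ge cm^r$.

Finally, suppose that $t'\in\mathcal L$ is strictly contained in $t\in\mathcal L$. If $t'$ contains the tip of $t$, this vertex is also the farthest one from the base of $t'$, so it is the tip of $t'$. Exploring from the cap shows that the sequence of $t'$ is a strict prefix of that of $t$, which contradicts the definition of $J$. Otherwise $t'$ lies in a single irreducible tube of $t$. That tube has at most $r+1$ vertices whereas $t'$ has at least $r+2$, again a contradiction.
\end{proof}

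\begin{proposition}\label{prop:low}
For each fixed integer $M\ge1$, with $r=\lfloor D\log n\rfloor-M$, we have $\PP(\diam(T_{n,g})\le3r)\le Cm^M+o(1)$.
\end{proposition}

\begin{proof}
Let $\Lambda=6n\sum_{t\in\mathcal L}\lambda^{|t|}\ge cm^{-M}$. We may assume that $\Lambda\ge4$. Let $X$ be the number of oriented loops of $T_{n,g}$ that bound a pocket of $\mathcal L$ on their right. By Theorem~\ref{thm:enum}(ii),
\[
\EE X=\frac{6n}{\tau(n,g)}\sum_{t\in\mathcal L}\phi(2g-1,(1),N-1-|t|)=(1+o(1))\Lambda .
\]
In the dual, a pocket is a planar part cut off by a bridge. Since $g>0$, two pockets are nested or have disjoint interiors. By Lemma~\ref{lem:pocket}, those counted by $X$ have disjoint interiors.

Removing two of them, $t$ and $t'$, leaves a surface of type $(2g,(1,1),N-2-|t|-|t'|)$ if their bases differ, and of type $(2g-1,(2),N-1-|t|-|t'|)$ otherwise. By Theorem~\ref{thm:enum}(ii), these two cases contribute $(1+o(1))\Lambda^2$ and $O(\Lambda^2/n)$ to $\EE[X(X-1)]$. Chebyshev's inequality gives $\PP(X<\Lambda/2)\le5/\Lambda+o(1)$.

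By Proposition~\ref{prop:typ} and \eqref{Psi}, the expected number of ordered pairs whose bases are within distance $r$ is at most $(\zeta_r+o(1))\Lambda^2$, and $\zeta_r\le Cm^M$. When $X\ge\Lambda/2$, there are at least $\Lambda^2/8$ ordered pairs. So with probability at least $1-Cm^M-o(1)$, two of the pockets have bases at distance more than $r$. Their deepest vertices are then at distance more than $3r$.
\end{proof}

\section{Counting triangulations with boundaries}\label{sec:enum}

In this section we prove Theorems~\ref{thm:enum} and~\ref{thm:count}.

\subsection{Intersection numbers}

For $\bd=(d_1,\dots,d_k)$ with $\sum d_i=3\sg-3+k$ and $\mathsf n=2\sg-2+k>0$, let
\[
\langle\tau_{d_1}\cdots\tau_{d_k}\rangle_\sg=\int_{\overline{\mathcal M}_{\sg,k}}\psi_1^{d_1}\cdots\psi_k^{d_k},
\qquad
\cc(\bd)=\frac{4^\sg\prod_i(2d_i+1)!!}{3^{\mathsf n}\,(\mathsf n-1)!}\,\langle\tau_{d_1}\cdots\tau_{d_k}\rangle_\sg .
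\]
The bracket vanishes for other $\bd$ and is extended by multilinearity. In this normalisation the dilaton equation is $\cc(1,\bd)=\cc(\bd)$. The string equation is
\[
\cc(0,\bd)=\sum_{j:\,d_j\ge1}\frac{2d_j+1}{3\mathsf n-3}\,\cc(d_1,\dots,d_j-1,\dots,d_k),
\]
where $\mathsf n$ refers to $(0,\bd)$.

\begin{theorem}[{Guo, Yang and Zagier \cite[Theorem 1]{GYZ}}]\label{thm:GYZ}
There is an absolute constant $K_1$ such that $|\cc(\bd)-1/\pi|\le K_1/\sg$ for all large enough $\sg$, all $k\ge1$ and all $\bd$ of genus $\sg$ with $d_1,\dots,d_k\ge1$.
\end{theorem}

Entries equal to zero are also studied in \cite{GYZ}. We only need the following consequence of the string equation, in which all constants are absolute.

\begin{lemma}\label{lem:zeros}
The numbers $\cc(\bd)$ are bounded. If $\sg\ge1$ and $\bd$ has $z$ zeros, then $\cc(\bd)=1/\pi+O((1+z^2)/\sg)$.
\end{lemma}

\begin{proof}
For $z=0$, use Theorem~\ref{thm:GYZ} and note that by the dilaton equation only finitely many values occur in each genus. For $z\ge1$, the coefficients in the string equation add up to $(3\mathsf n-z)/(3\mathsf n-3)$. In genus $0$ we always have $z\ge3$, so $\cc(\bd)\le\cc(0,0,0)$.

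Let $\sg\ge1$ and $z\ge1$. Let $o$ be the number of entries equal to $1$, and let $S=\sum_{d_j\ge2}(2d_j+1)$. Then $S\ge6\sg-3+2z$ and $3\mathsf n-3=3o+S+z-3$. The string equation therefore writes $\cc(\bd)$ as a convex combination of two kinds of terms: values at shorter tuples with $z$ zeros, and $\frac{S}{S+z-3}$ times values at shorter tuples with $z-1$ zeros. This factor is $1+O(z/\sg)$. It is at most $5/3$, and at most $1$ when $z\ge3$. Both claims follow by iterating.
\end{proof}

\subsection{An exact formula}

Introduce the following series in $u$ and $y$, which have nonnegative coefficients:
\[
G=\frac{6\varrho^{3/2}}{1-12\sh L(y)},\qquad B_p=\varrho^p\sum_{j<p}\binom{2j}j\Big(\frac{1-y}4\Big)^{j-p}.
\]
Relations between maps with simple boundaries and Kontsevich's graphs are known, see \cite{BCG}. The elimination of $\tau_0$ in the next proof is the change of variables of Itzykson and Zuber \cite{IZ}.

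\begin{proposition}\label{prop:exact}
For every type with $\chi\ge1$,
\[
\phi(\chi,\bp,v)=\frac{\bar\cc}4\,\Gamma(\chi)\,[u^vy^{(3\chi-\ell)/2}]\;G^\chi\prod_{i=1}^\ell B_{p_i},
\]
where $\bar\cc$ is a convex combination of numbers $\cc(\bd)$ of genus $\sg$ with at most $\ell$ zeros.
\end{proposition}

\begin{proof}
Let $\st(z)=\sum_{d\ge0}(2d-1)!!\,z^{-2d-1}\tau_d$. Kontsevich's formula \cite{Kon} states that
\[
\langle\st(z_1)\cdots\st(z_k)\rangle_\sg=\sum_{\mathcal G}\frac{2^{-\#\text{vertices}}}{|\mathrm{Aut}\,\mathcal G|}\prod_{\text{edges}}\frac2{z_i+z_j}.
\]
The sum is over trivalent ribbon graphs of genus $\sg$ with $k$ numbered faces, and $i,j$ are the faces on the two sides of the edge.

Take the dual of a surface, prune its trees and erase the vertices of degree $2$. This leaves a trivalent graph with $\ell+v$ faces and $2(\chi+v)$ vertices. Conversely, we recover the dual by grafting along each edge a sequence of binary trees, each on either side. Give weight $x_i$ to a leaf in face $i$, with $x_i=0$ for $i>\ell$, and set $z_i=\sqrt{1-4x_i}$. Binary trees in face $i$ have generating function $(1-z_i)/2$, so an edge receives the weight $2/(z_i+z_j)$. Rooting the boundaries and forgetting the numbering of the other faces, we obtain
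\[
\sum_v\phi(\chi,\bp,v)u^v=4^\chi\Big(\prod_{i\le\ell}p_i[x_i^{p_i}]\Big)\Big\langle\prod_{i\le\ell}\st(z_i)\;e^{4u\st(1)}\Big\rangle_\sg .
\]

Since $\chi\ge1$, the string equation shows that inserting $e^{w\tau_0}$ amounts to replacing every other $\tau_d$ by $\sum_j\frac{w^j}{j!}\tau_{d-j}$. This fixes $\tau_0$ and sends $\st(z)$ to $\st(\sqrt{z^2-2w})$. Take $w=4\sh/\varrho$, so that $1-2w=1/\varrho$ and $w=4u\sqrt\varrho$. Writing $e^{4u\st(1)}=e^{w\tau_0}e^{4u\st(1)-w\tau_0}$, we see that the bracket equals
\[
\Big\langle\prod_{i\le\ell}\st\Big(\sqrt{(1-4\varrho x_i)/\varrho}\Big)\exp\Big(4u\sum_{d\ge1}(2d-1)!!\,\varrho^{d+1/2}\tau_d\Big)\Big\rangle_\sg .
\]
Expand the exponential. In the term of order $k$ we have $\sum(d_i+\frac12)=\frac32(\chi+k)$. By the definition of $\cc$, the series $\sum_v\phi(\chi,\bp,v)u^v$ equals
\[
\frac{(12\varrho^{3/2})^\chi}{4^\sg}\sum_{k\ge0}\frac{\Gamma(\chi+k)}{k!}(12\sh)^k\sum_{\bd}\frac{\cc(\bd)}{\prod_{i\le\ell+k}(2d_i+1)}\prod_{i\le\ell}\varrho^{p_i}p_i[x^{p_i}](1-4x)^{-d_i-1/2}.
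\]
Here $d_i\ge1$ for $i>\ell$, and $\sum_{i\le\ell}d_i+\sum_{i>\ell}(d_i-1)=(3\chi-\ell)/2$.

All terms have nonnegative coefficients in $u$. So in the coefficient of $u^v$ we may replace $\cc(\bd)$ by an average $\bar\cc$. Let $y$ mark the left side of the last constraint. Each $i>\ell$ then contributes $L(y)$, and the sum over $k$ is $\Gamma(\chi)(1-12\sh L(y))^{-\chi}$. A boundary of length $p$ contributes
\[
\varrho^p\sum_{d\ge0}\frac{y^d}{2d+1}\,p[x^p](1-4x)^{-d-1/2}=\varrho^p[x^{p-1}]\frac{2}{(1-4x-y)\sqrt{1-4x}}=\frac{B_p}2 .
\]
It remains to note that $4^{-\sg}2^{-\ell}=2^{-\chi-2}$.
\end{proof}

\subsection{The local limit estimate}

Let $X$ be a random vector of $\mathbb Z^2$ with $\PP(X=(i,j))$ proportional to $\lambda^is^{2j}[u^iy^j]G$. Let $W_\chi$ be the sum of $\chi$ independent copies of $X$. Let $Y$ be independent of these and defined in the same way from $\prod B_{p_i}$. At $(u,y)=(\lambda,s^2)$ we have $G=\alpha s^3$ by \eqref{theta}, and $sB_p=\beta^pH(p)$. So Proposition~\ref{prop:exact} becomes
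\begin{equation}\label{prob}
\phi(\sigma)=\frac{\bar\cc}4\,\omega(\sigma)\prod_iH(p_i)\times\PP\Big(W_\chi+Y=\Big(v,\frac{3\chi-\ell}2\Big)\Big).
\end{equation}

To compute the moments of $X$, write $G=6y^{3/2}/(u\mathcal B)$ with $\mathcal B=y^{3/2}/\sh-12(\operatorname{artanh}\sqrt y-\sqrt y)$. Then $\mathcal B(\lambda,s^2)=2\theta s\rho/h$, and
\[
u\partial_u\mathcal B=-\frac{y^{3/2}\varrho}{\sh(1-4\sh)},\qquad y\partial_y\mathcal B=\frac32y^{3/2}\Big(\frac1\sh-\frac4{1-y}\Big).
\]
Hence $\EE X=(\frac{1-2\theta}{2\theta},\frac32)$. Differentiating once more gives the covariance matrix $\Sigma$:
\begin{equation}\label{cov}
\begin{gathered}
\Sigma_{11}=\frac1{4\theta^2}+\frac{4h\rho-s^2}{2\theta s^4},\qquad\Sigma_{12}=\frac3{4\theta},\qquad\Sigma_{22}=\frac{3s^4}{16\theta h\rho},\\
\det\Sigma=\frac{3\big(s^4-2\theta(1-2h+16h^2)\big)}{64\,\theta^3h\rho}.
\end{gathered}
\end{equation}
The law of $X$ varies with $n$, so we need a uniform local limit theorem. For $z=(z_1,z_2)$ write $\tilde z=(s^4z_1,z_2)$, and let $\tilde\Sigma$ be the covariance matrix of $\tilde X$.

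\begin{lemma}\label{lem:llt}
The eigenvalues of $\tilde\Sigma$ lie in $[c,C]$. If $\chi\ge g/2$, then $\PP(W_\chi=z)\le Cs^4/g$ for all $z\in\mathbb Z^2$. If $|\chi-2g|\le g^{0.1}$ and $\xi=\tilde z-\chi\EE\tilde X$ is $O(g^{0.52})$, then
\[
\PP(W_\chi=z)=\frac{1+O(g^{-0.4})}{4\pi g\sqrt{\det\Sigma}}\exp\Big(-\frac{\langle\xi,\tilde\Sigma^{-1}\xi\rangle}{4g}\Big).
\]
\end{lemma}

\begin{proof}
Tilting the law by $e^{\langle t,\tilde X\rangle}$ amounts to evaluating $G$ at
\begin{equation}\label{uy}
(u,y)=(\lambda e^{s^4t_1},s^2e^{t_2}).
\end{equation}
By \eqref{theta}, the denominator of $G$ lies in $[\frac25s^2,s^2]$ at $t=0$. By \eqref{tilt}, it changes by $O(s^2|t|)$ for $|t|\le c$. So $\log G$ changes by $O(|t|)$, and $\EE e^{c|\tilde X|}\le C$.

We now bound the characteristic function under any tilt with $|t|\le c$. By \eqref{tilt}, the probability weights $w_k=u^k[u^k]\sh/\sh(u)$ are at least $ck^{-3/2}$ for $1\le k\le2+cs^{-4}$. For $|\vartheta|\le\pi$ it follows that
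\[
1-\Big|\frac{\sh(ue^{i\vartheta})}{\sh(u)}\Big|^2\ge w_1\sum_{k\ge1}w_{k+1}(1-\cos k\vartheta)\ge c\,\vartheta^2\min(s^{-4},|\vartheta|^{-1})^{3/2}.
\]
For $\vartheta=s^4q_1$, the right side is $cs^2\min(q_1^2,|q_1|^{1/2})$. Similarly, the first two coefficients of $L$ give $|L(ye^{iq_2})|\le(1-cs^2q_2^2)L(y)$ for $|q_2|\le\pi$. Inserting these bounds in the denominator of $G$ yields
\begin{equation}\label{char}
|\EE_te^{i\langle q,\tilde X\rangle}|\le\frac1{1+c\min(|q|^2,|q|^{1/2})}\qquad\text{for }|q_1|\le\pi s^{-4},\ |q_2|\le\pi .
\end{equation}
Letting $q\to0$ gives the lower bound on $\tilde\Sigma$. On the same domain of $q$, Fourier inversion reads
\[
\PP_t(W_\chi=z)=\frac{s^4}{4\pi^2}\int e^{-i\langle q,\tilde z\rangle}\big(\EE_te^{i\langle q,\tilde X\rangle}\big)^\chi dq .
\]
With \eqref{char}, this gives the uniform upper bound.

For the last claim, take $t=\tilde\Sigma^{-1}\xi/\chi=O(g^{-0.48})$. Under this tilt, $\tilde W_\chi$ has mean $\tilde z+O(g^{0.04})$ and covariance $\chi\tilde\Sigma+O(g^{0.52})$. By \eqref{char}, the region $|q|\ge g^{-0.49}$ contributes $O(e^{-cg^{0.02}})$ to the integral. Elsewhere, Taylor's formula shows that the integrand is $(1+O(g^{-0.4}))e^{-\chi\langle q,\tilde\Sigma q\rangle/2}$. Since $\det\tilde\Sigma=s^8\det\Sigma$, we get $\PP_t(W_\chi=z)=(1+O(g^{-0.4}))/(2\pi\chi\sqrt{\det\Sigma})$. Removing the tilt multiplies this by
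\[
e^{-\langle t,\tilde z\rangle}\big(\EE e^{\langle t,\tilde X\rangle}\big)^\chi=\exp\Big(-\frac{\langle\xi,\tilde\Sigma^{-1}\xi\rangle}{2\chi}+O(g|t|^3)\Big).
\]
The effect of replacing $\chi$ by $2g$ is within the stated error.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:enum}]
Set $A=(16\pi^2g\sqrt{\det\Sigma})^{-1}$, so that $A\ge cs^4/g$. Item (i) follows from \eqref{prob} and Lemmas~\ref{lem:zeros} and~\ref{lem:llt}, by conditioning on $Y$.

For (ii), keep the parametrisation \eqref{uy} and set $\psi(t)=\log\frac{4\varrho}{1-y}$. Then $\psi(0)=\log\beta$, and the first two derivatives of $\psi$ are $O(s^2)$ for $|t|\le c$. The quantity $B_pe^{-p\psi}$ is a partial sum of the positive series $\sum_j\binom{2j}j(\frac{1-y}4)^j=y^{-1/2}$. Its logarithmic derivative in $t_2$ is at most that of the full sum in absolute value, namely $\frac12$. Therefore
\[
\log\EE\exp\big\langle t,\tilde Y-|\bp|\nabla\psi(0)\big\rangle=O\big(s^2|\bp||t|^2+\ell|t|\big).
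\]
Let $\sigma$ be regular. Taking $|t|=g^{-0.3}$ shows that $\tilde Y=|\bp|\nabla\psi(0)+O(g^{0.4})$ outside an event of probability $O(e^{-g^{0.1}})$. Also $\chi\EE\tilde X=(s^4N,\frac32\chi)+O(g^{0.1})$. Set
\[
\xi(\sigma)=(s^4(v-N),0)-|\bp|\nabla\psi(0)=O(g^{0.52}).
\]
We condition on $Y$ in \eqref{prob} and apply Lemma~\ref{lem:llt} with $\xi=\xi(\sigma)+O(g^{0.4})$. Since $\bar\cc=1/\pi+O(g^{-0.8})$, we obtain
\[
F(\sigma)=(1+O(g^{-0.08}))\exp\Big(-\frac{\langle\xi(\sigma),\tilde\Sigma^{-1}\xi(\sigma)\rangle}{4g}\Big)+O(e^{-g^{0.1}}).
\]
The exponential is at least $e^{-Cg^{0.04}}$, so the last term is negligible. For a small type $\xi(\sigma)=O(g^{0.4})$, and for close types $\xi(\sigma')-\xi(\sigma)=O(g^{0.4})$. This proves (ii).

For (iii) with $\chi\ge1$, Proposition~\ref{prop:exact} and the bound $\sqrt yB_p\le e^{p\psi}$ give
\[
\sum_v\phi(\chi,\bp,v)u^v\le C\,\Gamma(\chi)\,(y^{-3/2}G)^\chi e^{|\bp|\psi(t)} .
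\]
Take $t_2=-c_2$ with $c_2$ small, and then $t_1=c_1>0$ much smaller than $c_2$. Then $y^{-3/2}G\le5\alpha/4$. Since $\partial_{t_2}\psi\ge y$, we also have $\psi(t)\le\log\beta-cs^2$. For $\chi=0$, use \eqref{cyl} and $4\varrho=\beta(1-s^2)(1+O(s^2t_1))\le\beta e^{-s^2/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By \eqref{root} and Theorem~\ref{thm:enum}(ii), $\tau(n,g)\sim A\,(2g-2)!\,\alpha^{2g-1}\beta s\lambda^{1-N}$. Substitute $\beta s\lambda/\alpha=\theta s^2/(3\rho)$ and \eqref{cov}.
\end{proof}

\section{Growth of hulls}\label{sec:growth}

It remains to prove Lemma~\ref{lem:exc} and Propositions~\ref{prop:good} and~\ref{prop:growth}.

\subsection{Exceptional steps are rare}

\begin{proof}[Proof of Lemma~\ref{lem:exc}]
Write $M=\chi-1$. An exceptional step that discards nothing has weight $\beta/(M\alpha)=O(\gamma)$. A step that discards a surface of type $(\chi',\bp',v')$, with $0\le\chi'\le M/2$, has weight
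\[
\frac{\beta}{M\alpha}\cdot\frac{\Gamma(M-\chi')}{\Gamma(M)}\,\alpha^{-\chi'}\beta^{-|\bp'|}\lambda^{v'} .
\]
The discarded surface lies on the left or on the right. It has one new boundary and at most $\chi'+1$ former ones, which can be chosen in at most $\min(2^\ell,\ell^{\chi'+1})$ ways. We sum over the discarded surfaces with Theorem~\ref{thm:enum}(iii). After decreasing $c$, a factor $e^{-cs^2|\bp'|}$ is left over, and its sum over the length of the new boundary is $O(s^{-2})$. For $1\le j\le M/2$ we have $\Gamma(j)\Gamma(M-j)/\Gamma(M)\le2\binom Mj^{-1}\le2(j/M)^j$. The sum in the lemma is thus at most
\[
C\gamma s^{-2}\Big(\ell+\sum_{1\le j\le M/2}\min(2^\ell,\ell^{j+1})\Big(\frac{3j}{2M}\Big)^j\Big).
\]
Since $\ell\le g^{0.1}$, the terms with $j\le\sqrt M$ add up to at most $\ell$. The others add up to at most $2^\ell\sum_{j>\sqrt M}(3/4)^j\le1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
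Stop the exploration as soon as its history is no longer good. Before each step we then have $|\bp|=O(s^{-2}g^{0.51})$, $\ell\le2+g^{0.03}$ and $\chi\ge2g-1-g^{0.03}$. Since we keep the component with the larger $\chi$, the last step leaves $\chi\ge g/2$, and \eqref{dom} applies.

At each step, let $z$ be the sum of $\text{weight}\times e^{c\cdot\text{cost}}$ over the exceptional outcomes. By Lemma~\ref{lem:exc},
\[
z=O\big(\gamma|\bp|+\gamma\ell s^{-2}\big)=O(s^3g^{-0.49}).
\]
Define a comparison process $\mathbb Q$ as follows. With probability $1/(1+z)$, it takes the next step of an i.i.d.\ sequence of law $\nu$, and it dies if this step does not fit on the peeled boundary. Otherwise it takes an exceptional step, with probability proportional to $\text{weight}\times e^{c\cdot\text{cost}}$. The product of the factors $1+z$ over $K$ steps is at most $\exp(Cg^{0.02})$. So every stopped history satisfies
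\begin{equation}\label{Q}
\PP(\text{history})\le\exp\big(Cg^{0.02}-c\cdot\text{cost}\big)\,\mathbb Q(\text{history}).
\end{equation}
In particular, (G1) fails with probability at most $\exp(-cg^{0.03})$.

By \eqref{step}, for $|t|\le s^2/2$,
\begin{equation}\label{mgf}
\EE_\nu e^{t\delta}=1+\rho^{-1/2}(e^t-1)\sqrt{1-4he^{-t}}=1+at+O(t^2/s).
\end{equation}
We have $\nu(\delta=1)=\rho^{-1/2}$. By the symmetry between left and right,
\[
\EE_\nu e^{tR}=1+\tfrac12\big(\EE_\nu e^{-t\delta}-1-\rho^{-1/2}(e^{-t}-1)\big)=1+bt+O(t^2/s).
\]
Moreover, \eqref{step} and \eqref{tilt} give $\EE_\nu e^{cs^4V}=1+O(s^3)$. Apply the exponential maximal inequality to the i.i.d.\ sequence, with $t=\pm cs^2g^{-0.02}$ for $\delta$ and $R$. Under $\mathbb Q$, each block violates (G2) with probability at most $\exp(-cg^{0.04})$, provided the constant in (G2) is large enough. There are fewer than $g$ blocks.

Finally, let $p$ be the length of a given boundary during a stretch of ordinary steps. By \eqref{mgf}, $e^{-s^2p/2}$ is a supermartingale under $\mathbb Q$. So $p$ falls by more than $\Delta$ with probability at most $\exp(-g^{0.06}/2)$. There are at most $(2+g^{0.03})^2$ pairs made of a stretch and a boundary. Combining these bounds with \eqref{Q} proves the proposition.
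\end{proof}

\subsection{From steps to layers}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
The argument is deterministic. By \eqref{lln}, $|\bp|$ decreases by at most $O(\Delta)$ over any interval of steps. In particular, a single step swallows $O(\Delta)$ vertices.

Consider a layer with initial length $P$. A \emph{run} is a maximal string of consecutive ordinary steps that use the same arc. The layer starts with $O(g^{0.03})$ arcs, and each exceptional step adds at most one. So there are $O(g^{0.03})$ runs. We claim that the number of old vertices swallowed in a run is $\sum R+O(\Delta)$.

The vertices swallowed on the right belong to the current arc, and so are old, except possibly at the last step of the run. On the left, the boundary vertices created during the run sit next to the peeled edge and are swallowed first. So the number of other vertices swallowed on the left is the maximum, over initial segments of the run, of
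\[
\#\{\text{vertices swallowed on the left}\}-\#\{\text{boundary vertices created}\}.
\]
This difference is at most the decrease of $|\bp|$ over the segment, which is $O(\Delta)$. The claim follows.

Exceptional steps change the number of old vertices by $O(s^{-2}g^{0.03})$ in total. Hence, by \eqref{lln}, the number of old vertices left after $k$ steps of the layer is
\begin{equation}\label{old}
P-bk\,(1+O(g^{-0.02}))+O(s^{-2}g^{0.09}).
\end{equation}
This number is positive during the layer and vanishes at its end, which proves (a).

For (b), set $U_j=P_0+ak_j$. By \eqref{lln} and $P_0\ge s^{-2}g^{0.13}$, we have $P_j=(1+O(g^{-0.02}))U_j$. By \eqref{old}, the next layer requires $(1+O(g^{-0.02}))P_j/b$ steps. Since $a/b=m^{-1}-1$ and $1-m\le2s$,
\[
U_{j+1}=U_j\Big(1+\frac ab\big(1+O(g^{-0.02})\big)\Big)=m^{-1}U_j\big(1+O(sg^{-0.02})\big).
\]
In particular $U_{j+1}\ge(1+cs)U_j$. As $U_j$ stays between $s^{-2}$ and $s^{-2}g$, there are $O(s^{-1}\log g)$ layers. The accumulated relative error is $O(g^{-0.02}\log g)$, which proves (b).
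\end{proof}

\end{document}
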